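# Inverting the continuum geometric RSK correspondence: the KPZ line ensemble determines the white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multi-layer extension of the stochastic heat equation sends white noise on a strip $[0,t]\times\mathbb R$ to a sequence of functions on $\mathbb R$. It is the intermediate disorder limit of the geometric RSK correspondence, and it gives rise to the KPZ line ensemble. We prove that this map is almost surely invertible: the line ensemble at time $t$ determines the noise in the whole strip. So does the KPZ sheet. We also give a sharp criterion for Busemann functions. If a set of slopes $\Lambda$ is bounded on one side, its Busemann functions at one time determine the entire past of the noise if and only if $\sum_{\lambda\in\Lambda}(1+\lambda^2)^{-1}=\infty$. The main tool is a deterministic estimate for totally positive kernels.

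## 1 Introduction

The Robinson–Schensted–Knuth (RSK) correspondence turns an array of weights into the last passage times of one, two, three and more non-intersecting paths. Its geometric version [COSZ] does the same for polymer partition functions. Both maps are bijections, so the multi-path quantities are a system of coordinates on the environment.

Corwin and Nica [CN] proved that, under intermediate disorder scaling and for general iid weights, the partition function of $n$ non-intersecting paths converges to the $n$-th layer $\mathcal Z_n$ of O'Connell and Warren's extension of the stochastic heat equation [OW]. O'Connell and Warren proposed the map from the noise to $(\mathcal Z_n)_{n\ge1}$ as a continuum RSK correspondence. The layers are continuous and positive [LW]. Up to additive constants, the curves $\log(\mathcal Z_n/\mathcal Z_{n-1})$ form the KPZ line ensemble [CH, N].

To our knowledge it has remained open whether this continuum correspondence can be inverted. The discrete bijection does not settle the question. An environment with $N$ time steps has of order $N$ layers, and the discrete inverse uses all of them. The limit retains only layers whose index stays bounded.

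In this paper we construct the inverse (Theorem 1.2). We also show that the noise is determined by the fundamental solution between two fixed times (Theorem 1.4), and we determine which one-sided families of Busemann functions suffice (Theorem 1.6). For lattice polymers with general weights, the result says that boundedly many layers approximately determine the coarse-grained environment (Corollary 1.8). We do not address the fixed-temperature universality conjecture discussed in [CN].

The closest earlier work is at zero temperature. Dauvergne and Virág [DV] built the directed landscape bijectively from independent Brownian motions, which are multi-path Busemann functions. They deduced that the Airy line ensemble determines the landscape on a strip. We take from them the idea of recovering the environment through a semi-discrete model run across Busemann lines of large slope. At positive temperature, the relation between the line ensemble and the KPZ sheet has been studied by Wu [W]; see also [VW, DS]. Our Proposition 2.6 belongs to that circle of results, and we claim no priority for its statement. The new step is the passage from data on the boundary of the strip to the noise in its interior.

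The mechanism is as follows. A linear combination of $k$ solutions can be made to vanish to order $k-1$ at a distant point. In terms of paths, $k-1$ polymers end at that point and push one further polymer along their arctic curve, until it leaves along a tangent, as in the tangent method of [CS]. The take-off point then acts as a point source inside the strip. We make this precise without tracking any paths. Lemma 3.2 shows that a solution with the maximal number of zeros, whose final profile is roughly Gaussian, must be close to the solution from a single point source.

### 1.1 Conventions

Throughout, $\xi$ is white noise on $\mathbb R^2$, with time as the first coordinate. By scaling, there is no loss in giving it unit strength. For an interval $I$, let $\mathcal F_I$ be generated by $\xi$ on $I\times\mathbb R$. All $\sigma$-algebras are completed, so measurability passes to limits in probability.

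Write $p_t(y)=(2\pi t)^{-1/2}e^{-y^2/2t}$, $\mathbb W_n=\{y_1\le\dots\le y_n\}$, $\Delta(\vec y)=\prod_{i<j}(y_j-y_i)$ and $\vec 1=(1,\dots,1)$. Brownian motions are two-sided, have unit variance and vanish at $0$. We write $B(x,y)=B(y)-B(x)$.

### 1.2 Main results

**Definition 1.1.** For $s<t$, let $Z(s,x;t,y)$ be the Itô solution of
$$\partial_tZ=\tfrac12\partial_y^2Z+Z\xi,\qquad Z(s,x;s,\cdot)=\delta_x .$$
The $n$-th layer is
$$\mathcal Z_n(t,y)=p_t(y)^n\Big(1+\sum_{k\ge1}\int_{0<t_1<\dots<t_k<t}\int_{\mathbb R^k}\varrho_k\big((t_i,x_i)_{i\le k}\big)\prod_{i=1}^k\xi(dt_i,dx_i)\Big).$$
Here $\varrho_k$ is the $k$-point correlation function of $n$ non-intersecting Brownian bridges, all running from $(0,0)$ to $(t,y)$.

**Theorem 1.2.** For every $t>0$,
$$\sigma\big(\mathcal Z_n(t,y):n\ge1,\ y\in\mathbb R\big)=\mathcal F_{[0,t]} .$$
That is, the white noise on $[0,t]\times\mathbb R$ is almost surely a measurable function of the KPZ line ensemble at time $t$.

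**Remark 1.3.** None of the data is redundant. By the Gibbs property of the line ensemble [CH, N], the restriction of one curve to a bounded open interval is not determined by the rest of the ensemble. The theorem also shows that the ensemble at time $t$ determines the ensemble at every earlier time.

**Theorem 1.4.** For every $t>0$ and every non-empty open interval $I\subset\mathbb R$,
$$\sigma\big(Z(0,x;t,y):x\in I,\ y\in\mathbb R\big)=\mathcal F_{[0,t]} .$$

**Definition 1.5.** The exponentiated Busemann function of slope $\lambda$ at time $t$ is
$$b^\lambda_t(y)=\lim_{r\to-\infty}\frac{\int Z(r,x;t,y)e^{\lambda x}dx}{\int Z(r,x;t,0)e^{\lambda x}dx}.$$
The limit exists almost surely by [JRS].

**Theorem 1.6.** Let $\Lambda\subset\mathbb R$ be countable, and bounded above or bounded below. Then
$$\sigma\big(b^\lambda_t:\lambda\in\Lambda\big)=\mathcal F_{(-\infty,t]}\quad\Longleftrightarrow\quad\sum_{\lambda\in\Lambda}\frac1{1+\lambda^2}=\infty .$$

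**Remark 1.7.** Thus the slopes $\{\sqrt n:n\ge1\}$ determine the past, while the positive integers do not. For a bounded increasing sequence of slopes, the Busemann functions are equivalent to a sequence of independent Brownian motions (Proposition 2.3). We therefore obtain an isomorphism between that sequence and white noise on a half-plane. Divergence of the sum is sufficient for any countable $\Lambda$, by passing to a one-sided subset. We prove necessity only for one-sided sets.

For the lattice statement, let $\omega(i,x)$ be iid with mean zero, variance one and all exponential moments. Put $\beta_N=2^{-1/2}N^{-1/4}$. Take $n$ non-intersecting simple random walks that start from $(0,2,\dots,2n-2)$ and end in the same formation near $\sqrt N y$ at time $\lfloor Nt\rfloor$. Let $Z^N_n(y)$ be the average, over these walks, of the product of $e^{\beta_N\omega}/\mathbb Ee^{\beta_N\omega}$ over the visited sites. The main theorem of [CN] states that $Z^N_n(y)\Rightarrow\mathcal Z_n(t,y)/p_t(y)^n$. Set
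$$\omega^N(\varphi)=\sqrt2\,N^{-3/4}\sum_{i+x\text{ even}}\varphi(i/N,x/\sqrt N)\,\omega(i,x).$$

**Corollary 1.8.** Let $\varphi\in C_c((0,t)\times\mathbb R)$ and $\epsilon>0$. There are $d\in\mathbb N$, points $y_1,\dots,y_d$ and a bounded continuous function $\Phi$, none depending on the law of $\omega$, such that
$$\limsup_{N\to\infty}\mathbb P\Big(\big|\Phi\big((Z^N_n(y_i))_{n,i\le d}\big)-\omega^N(\varphi)\big|\ge\epsilon\Big)\le\epsilon .$$

### 1.3 Outline

Section 2 states the known results that we use and derives the main theorems from Propositions 2.4, 2.5 and 2.6. Section 3 contains two deterministic lemmas. Section 4 contains two estimates for the semi-discrete polymer. Section 5 combines these to prove the three propositions.

## 2 Definitions and Proof of Main Results

### 2.1 The stochastic heat equation and its determinants

**Proposition 2.1** ([AJRS] for (i); [OW, LW] for (ii)).

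(i) $Z$ has a continuous, strictly positive version on $\{s<t\}$ that satisfies the Chapman–Kolmogorov equation. The ratio $Z(s,x;t,y)/p_{t-s}(y-x)$ has mean one, and its law depends only on $t-s$. The model is invariant in law under translations, spatial reflection and time reversal.

(ii) Fix $s<t$. Almost surely,
$$M_n(\vec x,\vec y)=\frac{\det[Z(s,x_i;t,y_j)]_{i,j\le n}}{\Delta(\vec x)\Delta(\vec y)}$$
extends to a continuous, strictly positive function on $\mathbb W_n\times\mathbb W_n$. Its mean is the continuous extension of $\det[p_{t-s}(y_j-x_i)]/\Delta(\vec x)\Delta(\vec y)$. For $s=0$, the value $M_n(\vec0,y\vec1)$ is a deterministic positive multiple of $\mathcal Z_n(t,y)$.

In particular $Z(s,\cdot;t,\cdot)$ is *strictly totally positive*: all its minors at strictly increasing points are positive.

### 2.2 Semi-discrete polymers and Busemann functions

**Definition 2.2.** Given continuous functions $B_1,B_2,\dots$, the O'Connell–Yor partition function is, for $x<y$,
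$$O_k(x,y)=\int_{x<x_{k-1}<\dots<x_1<y}e^{B_k(x,x_{k-1})+\dots+B_2(x_2,x_1)+B_1(x_1,y)}\,dx_1\cdots dx_{k-1}.$$
We also set
$$u_1=e^{B_1},\qquad u_{k+1}(y)=\int_{-\infty}^yO_k(x,y)\,e^{B_{k+1}(x)}\,dx. \tag{2.1}$$

**Proposition 2.3** ([JRS] for (i); [GRSS] for (ii)).

(i) For each $\lambda$ there is a positive continuous function $\psi^\lambda$ on $\mathbb R^2$ such that $b_t^\lambda=\psi^\lambda(t,\cdot)/\psi^\lambda(t,0)$ and
$$\psi^\lambda(t,y)=\int Z(r,z;t,y)\,\psi^\lambda(r,z)\,dz\qquad(r<t).$$
The process $\log b^\lambda_t$ is an $\mathcal F_{(-\infty,t]}$-measurable Brownian motion with drift $\lambda$.

(ii) For $\lambda_1<\dots<\lambda_k$, the family $(b_t^{\lambda_j})_{j\le k}$ has the law of $(u_j/u_j(0))_{j\le k}$, where the $B_j$ in (2.1) are independent Brownian motions with drifts $\lambda_j$.

Repeated division and differentiation recovers $B_j$ from $u_1/u_1(0),\dots,u_j/u_j(0)$. So (ii) is an almost sure representation, in which $B_j$ is a function of $b^{\lambda_1}_t,\dots,b^{\lambda_j}_t$. We call $B_1,\dots,B_k$ the *lines* of these slopes at time $t$.

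### 2.3 Three reconstruction steps

The first step recovers the solution from an interior point source, up to a constant factor.

**Proposition 2.4.** Fix $s<t$ and $z\in\mathbb R$. Put
$$\tau=t-s,\qquad \ell_k=\sqrt{\tau(k-1)},\qquad \lambda^*_k=\frac{z-\ell_k}{\tau}-\frac12 .$$
Choose $k$ distinct slopes in $[\lambda_k^*,\lambda_k^*+1/k]$, and build $O_k$ from their lines at time $t$. Then for all $v_1<v_2$, in probability as $k\to\infty$,
$$\frac{O_k(-\ell_k,v_2)}{O_k(-\ell_k,v_1)}\longrightarrow\frac{Z(s,z;t,v_2)}{Z(s,z;t,v_1)} .$$

The second step decides when some slopes determine others.

**Proposition 2.5.** Let $\Lambda$ be countable and bounded above, and let $\mu\ge\sup\Lambda+1$. Then $b^\mu_t$ is measurable with respect to $\sigma(b_t^\lambda:\lambda\in\Lambda)$ if and only if $\sum_{\lambda\in\Lambda}(1+\lambda^2)^{-1}=\infty$.

The third step moves the starting point of the layers.

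**Proposition 2.6.** For all $x,y$, the variable $Z(0,x;t,y)$ is measurable with respect to $\sigma(\mathcal Z_n(t,\cdot):n\ge1)$.

### 2.4 Proof of Theorems 1.2, 1.4 and 1.6

**Lemma 2.7.** Let $t$ be fixed. Suppose that $Z(s,z;t,y)/Z(s,z;t,0)$ is $\mathcal G$-measurable for all $s<t$ and $z,y\in\mathbb R$. Then $\mathcal G\supset\mathcal F_{(-\infty,t]}$.

*Proof.* Fix $s$ and $z$, and put $X(y)=Z(s,z;t,y)/p_{t-s}(y-z)$. The chaos kernels of $X(y)$ are those of $X(z)$, sheared about time $s$ with slope $(y-z)/(t-s)$. Consider a kernel with compact support at times later than $s$. Two shears of it have disjoint supports once their slopes differ enough. By approximation in $L^2$, $\operatorname{Cov}(X(y),X(y'))\to0$ as $|y-y'|\to\infty$.

Hence $n^{-1}\int_0^nX(y)\,dy\to1$ in $L^2$. Dividing by $U(s,z):=Z(s,z;t,0)$ shows that $1/U(s,z)$ is $\mathcal G$-measurable.

In reversed time, $U$ solves the stochastic heat equation. Its weak form gives, for $s_1<s_2<t$ and $\chi\in C_c^\infty(\mathbb R)$,
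$$\int_{s_1}^{s_2}\!\!\int\chi U\,d\xi=\int\chi(z)\big(U(s_1,z)-U(s_2,z)\big)dz-\frac12\int_{s_1}^{s_2}\!\!\int\chi''U\,dz\,ds ,$$
where the left side is a backward Itô integral. These integrals are therefore $\mathcal G$-measurable.

Let $\varphi\in C_c((-\infty,t)\times\mathbb R)$. Approximate $\varphi/U$ uniformly by
$$\varphi_n(s,z)=\sum_{i,j}(\varphi/U)(s_i,z_j)\,\mathbf 1_{(s_{i-1},s_i]}(s)\,\chi_j(z),$$
where $(\chi_j)$ is a fine smooth partition of unity centred at the points $z_j$. These integrands are adapted in reversed time. The $\mathcal G$-measurable variables $\iint\varphi_nU\,d\xi$ then converge in probability to $\xi(\varphi)$. ∎

*Proof (of Theorem 1.4 for $I=\mathbb R$).* Let $\mathcal S$ be generated by $Z(0,\cdot;t,\cdot)$. By Proposition 2.3(i), every $b^\lambda_t$ is a function of $Z(0,\cdot;t,\cdot)$ and $b^\lambda_0$. Proposition 2.4 and Lemma 2.7 give $\mathcal F_{(-\infty,t]}\subset\mathcal S\vee\mathcal F_{(-\infty,0]}$.

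Let $X$ be bounded and $\mathcal F_{[0,t]}$-measurable. Since $\mathcal S\subset\mathcal F_{[0,t]}$, and $\mathcal F_{[0,t]}$ is independent of $\mathcal F_{(-\infty,0]}$,
$$X=\mathbb E[X\mid\mathcal S\vee\mathcal F_{(-\infty,0]}]=\mathbb E[X\mid\mathcal S].\qquad∎$$

*Proof (of Theorem 1.2, and of Theorem 1.4 in general).* The layers are $\mathcal F_{[0,t]}$-measurable. The reverse inclusion in Theorem 1.2 follows from Proposition 2.6 and the case just proved.

For general $I$, translate so that $0\in I$. By Proposition 2.1(ii), the values $Z(0,x;t,y)$ with $x\in I$ determine every $\mathcal Z_n(t,\cdot)$. Now apply Theorem 1.2. ∎

*Proof (of Theorem 1.6).* By reflection we may take $\Lambda$ bounded above. If the sum converges, Proposition 2.5 gives an $\mathcal F_{(-\infty,t]}$-measurable function that is not determined by the given Busemann functions.

If the sum diverges, Proposition 2.5 shows that they determine $b^\mu_t$ for every large $\mu$. Reflecting the noise in space replaces $b_t^\mu(y)$ by $b_t^{-\mu}(-y)$. Since $\lambda_k^*\to-\infty$, Proposition 2.4 and Lemma 2.7 apply to the reflected noise and complete the proof. ∎

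*Proof (of Corollary 1.8).* By Theorem 1.2 and continuity of the layers, $\xi(\varphi)$ is a limit in probability of bounded continuous functions of finitely many variables $\mathcal Z_n(t,y_i)/p_t(y_i)^n$. Choose one such function $\Phi$ whose error is at least $\epsilon$ with probability at most $\epsilon$.

In [CN], each $Z_n^N(y)$ is written as a polynomial chaos in the variables
$$\zeta=2N^{-1/2}\big(e^{\beta_N\omega}/\mathbb Ee^{\beta_N\omega}-1\big),$$
and the hypotheses of [CSZ, Theorem 2.3] are verified. That theorem gives joint convergence of finitely many such expansions. Include among them the linear expansion $\sum\varphi\,\zeta$, which differs from $\omega^N(\varphi)$ by $o(1)$ in $L^2$. Then the $Z_n^N(y_i)$ and $\omega^N(\varphi)$ converge jointly to their continuum counterparts, and the portmanteau theorem finishes the proof. ∎

## 3 Chebyshev Systems and Total Positivity

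### 3.1 Iterated integrals

The facts in this subsection are classical; see [K]. We include proofs because our functions are not smooth.

Let $w_1,\dots,w_n$ be positive and continuous. We say that $u_1,\dots,u_n$ are *generated* by these weights if
$$u_j(y)=w_1(y)\int^yw_2(x_1)\int^{x_1}\!\cdots\int^{x_{j-2}}w_j(x_{j-1})\,dx_{j-1}\cdots dx_1,$$
where each integral denotes some primitive. The functions (2.1) are generated by $w_1=e^{B_1}$ and $w_j=e^{B_j-B_{j-1}}$. Put $\kappa_n=1/\prod_{j<n}j!$.

**Lemma 3.1.**

(i) If $u_1,\dots,u_n$ are generated by $w$, then $\det[u_i(y_j)]>0$ for $y_1<\dots<y_n$. The determinant depends only on $w$, continuously for locally uniform convergence. As $\vec y\to a\vec1$, locally uniformly in $a$,
$$\frac{\det[u_i(y_j)]}{\Delta(\vec y)}\to\kappa_n\prod_{j\le n}w_j(a)^{n-j+1}.$$

(ii) In the same setting, let $f$ be the function in $u_n+\operatorname{span}(u_1,\dots,u_{n-1})$ that vanishes at $y_1<\dots<y_{n-1}$. Then $f>0$ on $(y_{n-1},\infty)$. As all the $y_i$ tend to $a$,
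$$f(y)\to w_1(y)\int_a^yw_2(x_1)\int_a^{x_1}\!\cdots\int_a^{x_{n-2}}w_n(x_{n-1})\,dx_{n-1}\cdots dx_1 .$$

(iii) Conversely, let $u_1,\dots,u_n$ be continuous. Suppose that for each $m\le n$, the function $\det[u_i(y_j)]_{i,j\le m}/\Delta(\vec y)$ extends continuously and positively to $\mathbb W_m$, with value $\kappa_mW_m(a)$ at $a\vec1$. Then $\det[u_i(y_j)]_{i,j\le n}$ equals the determinant of any family generated by $w_m=W_mW_{m-2}/W_{m-1}^2$, where $W_0=W_{-1}=1$.

*Proof.* (i) The functions $\hat u_i=(u_{i+1}/u_1)'$ are generated by $w_2,\dots,w_n$. Dividing each column by $w_1(y_j)$ and subtracting consecutive columns gives
$$\det[u_i(y_j)]=\prod_jw_1(y_j)\int_{y_1<x_1<y_2<\dots<x_{n-1}<y_n}\det[\hat u_i(x_j)]\,d\vec x .$$
The integral of $\Delta(\vec x)$ over this region is $\Delta(\vec y)/(n-1)!$. All claims follow by induction.

(ii) Positivity holds because $f(y)$ is a ratio of two determinants as in (i). By Rolle's theorem, $f$ is an iterated integral of the displayed form whose lower limits all lie in $[y_1,y_{n-1}]$. This gives the convergence.

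(iii) Let $v_1,\dots,v_n$ be generated by $w$. We show by induction that $u_m-v_m\in\operatorname{span}(v_1,\dots,v_{m-1})$. The case $m=1$ is immediate. For $y_1<\dots<y_m$ define
$$L_{\vec y}\,h=\frac{\det[v_1,\dots,v_{m-1},h](\vec y)}{\det[v_1,\dots,v_m](\vec y)} .$$
By the induction hypothesis and (i), $L_{\vec y}\,u_m\to1$ locally uniformly as the points coalesce.

Given $m+1$ points, the functional that omits an interior point is a convex combination of the two functionals that omit an end point. Indeed, the latter two span the functionals on these points that annihilate $v_1,\dots,v_{m-1}$. The two coefficients sum to one, by evaluation on $v_m$. They are positive, by comparing the signs of the weights given to the end points.

Iterating, $L_{\vec y}$ is a convex combination of functionals on consecutive points of any refinement of $\vec y$. Taking fine refinements gives $L_{\vec y}\,u_m=1$ for every $\vec y$. Thus $L_{\vec y}(u_m-v_m)\equiv0$, which is the claim. ∎

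### 3.2 Locating the source of an oscillating solution

**Lemma 3.2.** Let $Z(z,y)$ be a continuous, strictly totally positive kernel on $\mathbb R^2$, and let $k\ge2$. Let $h$ be continuous with at most $k-1$ zeros. Suppose that
$$f(y)=\int Z(z,y)h(z)\,dz$$
converges absolutely for all $y$, vanishes at $y_1<\dots<y_{k-1}$, and is positive on $(y_{k-1},\infty)$.

Fix $y_{k-1}<a_1<a_2<v_1<v_2<a_3$, and $z_-<z_+$, and $0<\theta<1/3$. Put $\rho_\pm(y)=Z(z_\pm,y)/f(y)$ and assume that, for $i=1,2$,
$$\rho_-(a_1)\le\theta\rho_-(a_2),\qquad\rho_-(v_i)\le\theta\rho_-(a_2),\qquad\rho_+(v_i)\le\theta\rho_+(a_3). \tag{3.1}$$
Then
$$(1-3\theta)\,\frac{Z(z_-,v_2)}{Z(z_-,v_1)}\le\frac{f(v_2)}{f(v_1)}\le\frac1{1-3\theta}\,\frac{Z(z_+,v_2)}{Z(z_+,v_1)} . \tag{3.2}$$

*Proof.* **Step 1: a positive representation of $f$.** The zeros of $h$ cut $\mathbb R$ into $m\le k$ open intervals. Let $\nu_1,\dots,\nu_m$ be the restrictions of $|h(z)|\,dz$ to them, from left to right. Write $Z(\nu,y)=\int Z(z,y)\,\nu(dz)$.

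Take any non-zero measures carried by disjoint sets ordered from left to right. Integrating the minors of $Z$ shows that the functions $Z(\nu,\cdot)$ have positive determinants at increasing points. So a non-trivial combination of $Z(\nu_1,\cdot),\dots,Z(\nu_m,\cdot)$ has at most $m-1$ zeros. Since $f$ is such a combination, $m=k$. Let $J$ be the last interval.

For $0\le j\le k-1$ and a measure $\nu$ lying to the right of $\nu_j$, define
$$K_j(\nu,y)=\frac{\det Z(\nu_1,\dots,\nu_j,\nu;\ y_1,\dots,y_j,y)}{\det Z(\nu_1,\dots,\nu_j;\ y_1,\dots,y_j)},$$
with $K_0=Z$ and $y_0=-\infty$. This is positive for $y>y_j$. By Sylvester's identity, a $2\times2$ minor of $K_j$ is a minor of $Z$ of order $j+2$ divided by one of order $j$. Hence, if $\nu'$ lies to the right of $\nu$,
$$K_j(\nu',y)/K_j(\nu,y)\ \text{ is increasing in }y>y_j. \tag{3.3}$$
Put $f_j=K_{j-1}(\nu_j,\cdot)$. Gaussian elimination gives
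$$K_j(\nu,y)=K_{j-1}(\nu,y)-\frac{K_{j-1}(\nu,y_j)}{f_j(y_j)}\,f_j(y). \tag{3.4}$$

The functions $f$ and $f_k$ lie in the same $k$-dimensional span, share $k-1$ zeros, and are positive to the right of them. So $f$ is a positive multiple of $f_k$. Writing $K(z,y)=K_{k-1}(\delta_z,y)$, we obtain
$$f(y)=\int_JK(z,y)\,\nu(dz) \tag{3.5}$$
for a positive measure $\nu$.

**Step 2: two monotonicity properties.** Fix $z\in J$, and consider $y>y_{k-1}$.

Take $\nu=\delta_z$ in (3.4) and divide by $K_{j-1}(\delta_z,y)$. By (3.3), the ratio $K_j/K_{j-1}$ is increasing in $y$ and at most one. Multiplying over $j$,
$$K(z,y)/Z(z,y)\ \text{ is increasing in $y$ and at most one.} \tag{3.6}$$

Next take $\nu=\nu_{j+1}$ in (3.4) and divide by $f_j$. By (3.3), the positive function $f_{j+1}/f_j$ is increasing. Hence $f_j/f$ is decreasing for every $j<k$. Summing (3.4) with $\nu=\delta_z$ gives $Z(z,\cdot)-K(z,\cdot)=\sum_{j<k}c_jf_j$ with all $c_j>0$. Therefore
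$$\big(Z(z,y)-K(z,y)\big)/f(y)\ \text{ is decreasing in }y. \tag{3.7}$$

**Step 3: $K$ is close to $Z$.** Let $z\in J$ with $z\ge z_-$. Using (3.7), then total positivity of $Z$, then (3.1),
$$1-\frac{K(z,a_2)}{Z(z,a_2)}\le\frac{Z(z,a_1)f(a_2)}{Z(z,a_2)f(a_1)}\le\frac{\rho_-(a_1)}{\rho_-(a_2)}\le\theta .$$
By (3.6) it follows that
$$(1-\theta)Z(z,y)\le K(z,y)\le Z(z,y)\qquad(z\in J,\ z\ge z_-,\ y\ge a_2). \tag{3.8}$$

**Step 4: the source lies in $[z_-,z_+]$.** Let $v\in\{v_1,v_2\}$. If $J$ contains a point $z<z_-$, then $z_-\in J$. For such $z$, (3.3) and (3.8) give
$$K(z,v)\le K(z,a_2)\frac{K(z_-,v)}{K(z_-,a_2)}\le\frac{K(z,a_2)}{1-\theta}\,\frac{Z(z_-,v)}{Z(z_-,a_2)} .$$
For $z\in J$ with $z>z_+$, total positivity and (3.8) give
$$K(z,v)\le Z(z,a_3)\frac{Z(z_+,v)}{Z(z_+,a_3)}\le\frac{K(z,a_3)}{1-\theta}\,\frac{Z(z_+,v)}{Z(z_+,a_3)} .$$
Integrate these bounds against $\nu$, and use (3.5) and (3.1). Each of the two regions contributes at most $\theta f(v)/(1-\theta)$ to (3.5).

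Set $S(v)=\int_{J\cap[z_-,z_+]}Z(z,v)\,\nu(dz)$. By (3.8) and the preceding bounds,
$$\frac{1-3\theta}{1-\theta}f(v)\le S(v)\le\frac1{1-\theta}f(v).$$
Finally, $Z(z,v_2)/Z(z,v_1)$ is increasing in $z$, so $S(v_2)/S(v_1)$ lies between its values at $z_-$ and $z_+$. This proves (3.2). ∎

## 4 Estimates for the Semi-discrete Polymer

### 4.1 Intermediate and weak disorder

For independent driftless Brownian lines, put
$$R_k(T)=\frac{(k-1)!}{T^{k-1}}\,e^{-T/2}\,O_k(0,T),$$
which has mean one. If instead the lines have drifts in $[\lambda,\lambda+\delta]$, subtracting the drifts gives
$$O_k(x,x+T)=e^{(\lambda+1/2)T}\,\frac{T^{k-1}}{(k-1)!}\,e^{\delta'T}R. \tag{4.1}$$
Here $0\le\delta'\le\delta$, and $R$ has the law of $R_k(T)$.

We use the one-path case of the main theorem of [N]. After Brownian scaling it states that, for $\tau>0$,
$$R_k\big(\sqrt{\tau(k-1)}\big)\Rightarrow X_\tau:=Z(0,0;\tau,0)/p_\tau(0). \tag{4.2}$$

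**Lemma 4.1.** For every $C<\infty$:

(i) $\displaystyle\lim_{A\to\infty}\limsup_{k\to\infty}\sup_{T\le C\sqrt k}\mathbb P(|\log R_k(T)|>A)=0$.

(ii) $\displaystyle\lim_{k\to\infty}\sup_{T\le C}\mathbb E|R_k(T)-1|=0$.

*Proof.* By scaling, $R_k(T)$ has the law of an average over paths of $e^{\sqrt T H-T/2}$, where $H$ is a centred Gaussian field of unit variance. Replacing $\sqrt TH$ by a field-valued Brownian motion at time $T$ makes this average a martingale in $T$. So $\mathbb E\,g(R_k(T))$ is non-decreasing in $T$ for convex $g$.

For (i), the upper tail follows from Markov's inequality. For the lower tail use $\mathbb P(R<\delta)\le e\,\mathbb Ee^{-R/\delta}$, together with monotonicity in $T$, (4.2) with $\tau>C^2$, and $X_\tau>0$.

For (ii), note that $\mathbb E|R-1|=2\mathbb E(1-R)_+$. By monotonicity and (4.2), the limit superior in (ii) is at most $2\mathbb E(1-X_\tau)_+$ for every $\tau>0$. This tends to zero as $\tau\to0$, since $\operatorname{Var}X_\tau\to0$. ∎

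### 4.2 The starting point of the stationary polymer

Let $B_1,\dots,B_{k+1}$ be independent Brownian motions with drifts $\lambda_1<\dots<\lambda_k<\mu$. Define the probability measure
$$Q^\mu_y(dx)=u_{k+1}(y)^{-1}\,O_k(x,y)\,e^{B_{k+1}(x)}\,\mathbf 1_{x<y}\,dx,$$
and the decreasing function
$$\mathfrak m(a)=\sum_{j\le k}(\log\Gamma)''(a-\lambda_j),\qquad a>\lambda_k .$$
In law, $Q_y^\mu$ is $Q_0^\mu$ translated by $y$.

We use the Burke property of the generalized Brownian queue [OY], applied to the $k$ lines in turn. It gives
$$u_{k+1}(0)\overset d=\prod_{j\le k}\gamma_j^{-1},\qquad\gamma_j\sim\text{Gamma}(\mu-\lambda_j)\ \text{ independent}. \tag{4.3}$$
The following argument is the method of [EJS]; see [LS] for the O'Connell–Yor polymer.

**Lemma 4.2.** If $0<\eta\le1$, $\mu-2\eta>\lambda_k$ and $r>0$, then
$$\mathbb EQ_0^\mu\big(x<-\mathfrak m(\mu-2\eta)-r\big)\le e^{-\eta^2r/2},\qquad\mathbb EQ_0^\mu\big(x>-\mathfrak m(\mu+2\eta)+r\big)\le e^{-\eta^2r/2}.$$

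*Proof.* Fix $X<0$. Let $W$ be a driftless Brownian motion independent of $B_1,\dots,B_k$. For $a,b>\lambda_k$ put $Y^{a,b}=Y_-^a+Y_+^b$, where
$$Y_-^a=\int_{-\infty}^XO_k(x,0)\,e^{W(X,x)+a(x-X)}dx,\qquad Y_+^b=\int_X^0O_k(x,0)\,e^{W(X,x)+b(x-X)}dx .$$
Then $Y_-^a$ decreases in $a$, and $Y_+^b$ increases in $b$.

Use the Cameron–Martin theorem to change the drift on $[X,0]$ from $b$ to $a$. The density is $\exp\{(b-a)D-(b^2-a^2)|X|/2\}$, where $D$ is the increment of the exponent over $[X,0]$. When both drifts equal $a$, the variable $e^{-D}Y^{a,a}$ has the law (4.3) with $\mu=a$. Hence
$$\mathbb E\big(Y^{a,b}\big)^{a-b}=e^{G(b)-G(a)},\qquad G(a)=\sum_{j\le k}\log\Gamma(a-\lambda_j)-\frac{a^2|X|}2 . \tag{4.4}$$
Note that $G''=\mathfrak m-|X|$.

Realize $B_{k+1}$ as $W(x)+\mu x$. By monotonicity,
$$Q_0^\mu(x<X)\le\frac{Y^{\mu-\eta,\,\mu-2\eta}}{Y^{\mu-\eta,\,\mu}},\qquad Q_0^\mu(x>X)\le\frac{Y^{\mu+2\eta,\,\mu+\eta}}{Y^{\mu,\,\mu+\eta}} .$$
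Use $Q\le Q^{\eta/2}$, the Cauchy–Schwarz inequality and (4.4). The two expectations are then at most
$$e^{\frac12[G(\mu-2\eta)-2G(\mu-\eta)+G(\mu)]}\qquad\text{and}\qquad e^{-\frac12[G(\mu)-2G(\mu+\eta)+G(\mu+2\eta)]} .$$
For the first threshold in the lemma, $G''\le-r$ on $[\mu-2\eta,\mu]$. For the second, $G''\ge r$ on $[\mu,\mu+2\eta]$, unless the threshold is non-negative, in which case the probability is zero. ∎

## 5 Reconstruction

### 5.1 Point sources – proof of Proposition 2.4

Put $F_k(y)=O_k(-\ell_k,y)$. Since $k-1=\ell_k^2/\tau$, for fixed $y$ we have
$$(\lambda_k^*+\tfrac12)y+(k-1)\log(1+y/\ell_k)=\frac{zy}\tau-\frac{y^2}{2\tau}+o(1).$$
By (4.1) and Lemma 4.1(i), there are constants $C_k$ such that
$$\log F_k(y)=C_k-\frac{(y-z)^2}{2\tau}+e_k(y),\qquad\lim_{A\to\infty}\sup_y\limsup_{k\to\infty}\mathbb P(|e_k(y)|>A)=0. \tag{5.1}$$

For small $\epsilon>0$ set
$$r=s+\epsilon,\qquad z_\pm=z\pm\epsilon^{1/3},\qquad L=\tau\epsilon^{-2/3},$$
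$$a_1=z-2L,\qquad a_2=z-L,\qquad a_3=z+L .$$
Let $\rho_\pm(y)=Z(r,z_\pm;t,y)/F_k(y)$. By Proposition 2.1(i), the variables $\log\big(Z(r,z_\pm;t,y)/p_{\tau-\epsilon}(y-z_\pm)\big)$ are tight, uniformly in $y$ and in $\epsilon\le\tau/2$. Completing the square in (5.1) gives
$$\log\rho_\pm(y)=C_{k,\epsilon}-\frac{\epsilon\,(y-z\mp L)^2}{2\tau(\tau-\epsilon)}+\text{error},$$
where the errors are tight when $k\to\infty$ first and $\epsilon\to0$ afterwards.

The deterministic part of $\log\rho_-$ is maximal at $a_2$, and that of $\log\rho_+$ is maximal at $a_3$. Each of the five ratios in (3.1) therefore has logarithm $-(\tfrac12+o(1))\epsilon^{-1/3}$ plus a tight error. Fix $\theta\in(0,1/3)$. In the same order of limits, with probability tending to one, (3.1) holds for $F_k$ with $\theta/2$ in place of $\theta$.

We now work on this event, with $k$ so large that $-\ell_k<a_1$. Let $\lambda_1<\dots<\lambda_k$ be the chosen slopes, and take nodes $y_1<\dots<y_{k-1}$ close to $-\ell_k$. Choose coefficients $\alpha_j$ so that
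$$\psi=\psi^{\lambda_k}-\sum_{j<k}\alpha_j\psi^{\lambda_j}$$
vanishes at these nodes at time $t$. Put $h=\psi(r,\cdot)$ and $f=\psi(t,\cdot)$. We check the hypotheses of Lemma 3.2 for the kernel $Z(r,\cdot;t,\cdot)$.

- By Proposition 2.3(i), $f(y)=\int Z(r,z';t,y)h(z')\,dz'$, with absolute convergence.
- By Proposition 2.3(ii) at time $r$ and Lemma 3.1(i), $h$ has at most $k-1$ zeros.
- By Proposition 2.3(ii) at time $t$ and Lemma 3.1(ii), $f$ is positive to the right of the nodes. As the nodes tend to $-\ell_k$, it converges on $(-\ell_k,\infty)$ to a positive multiple of $F_k$.

So (3.1) holds for $f$ once the nodes are close enough to $-\ell_k$. Applying Lemma 3.2 and letting the nodes converge,
$$(1-3\theta)\frac{Z(r,z_-;t,v_2)}{Z(r,z_-;t,v_1)}\le\frac{F_k(v_2)}{F_k(v_1)}\le\frac1{1-3\theta}\frac{Z(r,z_+;t,v_2)}{Z(r,z_+;t,v_1)} .$$
As $\epsilon\to0$, both ratios of $Z$ converge almost surely to $Z(s,z;t,v_2)/Z(s,z;t,v_1)$. Since $\theta$ is arbitrary, the proposition follows. ∎

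### 5.2 Which slopes suffice – proof of Proposition 2.5

Let $\Lambda_k$ be finite sets increasing to $\Lambda$. Let $\mathcal G_k$ and $\mathcal G$ be generated by the Busemann functions at time $t$ with slopes in $\Lambda_k$ and $\Lambda$ respectively. Write $O$ and $\mathfrak m_k$ for the objects of Section 4.2 built from the lines of $\Lambda_k$. The kernel $O$ is $\mathcal G_k$-measurable.

By Proposition 2.3(ii), for each $\mu\ge\sup\Lambda+1$,
$$b_t^\mu(y)=\frac{u(y)}{u(0)},\qquad u(y)=\int_{-\infty}^yO(x,y)\,e^{B(x)}\,dx, \tag{5.2}$$
where $B$ is a Brownian motion with drift $\mu$, independent of $\mathcal G_k$. Also, $|(\log\Gamma)'''(a)|$ is comparable to $a^{-2}$ for $a\ge1/2$. So on compact subsets of $[\sup\Lambda+\frac12,\infty)$, uniformly in $k$,
$$|\mathfrak m_k'|\asymp\sum_{\lambda\in\Lambda_k}(1+\lambda^2)^{-1}. \tag{5.3}$$

**Divergent sum.** We use a comparison of neighbouring slopes, as in the usual construction of Busemann functions; see [ARS]. Fix $v_1<v_2$ and $0<\eta\le1/4$. Put $\mu'=\mu+6\eta$ and $X_k=-\mathfrak m_k(\mu+3\eta)$. By (5.3), the distances from $X_k$ to $-\mathfrak m_k(\mu+2\eta)$ and to $-\mathfrak m_k(\mu+4\eta)$ tend to infinity. In particular $X_k\to-\infty$. Lemma 4.2 gives, in probability,
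$$Q^\mu_{v_2}(x>X_k)\to0,\qquad Q^{\mu'}_{v_1}(x<X_k)\to0 .$$

The kernel $O$ is a composition of kernels $e^{B_j(x,y)}\mathbf 1_{x<y}$, each with non-negative $2\times2$ minors. By the Cauchy–Binet formula, $O(x,v_2)/O(x,v_1)$ is non-decreasing in $x<v_1$. Let $T_k$ be its value at $x=X_k$, which is $\mathcal G$-measurable. Splitting the integrals (5.2) at $X_k$ gives
$$Q^\mu_{v_2}(x\le X_k)\,\frac{b_t^\mu(v_2)}{b_t^\mu(v_1)}\le T_k,\qquad Q^{\mu'}_{v_1}(x\ge X_k)\,T_k\le\frac{b_t^{\mu'}(v_2)}{b_t^{\mu'}(v_1)} .$$

Thus, up to errors tending to zero in probability, $\log T_k$ lies between the increments of $\log b_t^\mu$ and $\log b_t^{\mu'}$ over $[v_1,v_2]$. In particular these two increments are almost surely ordered. Their means differ by $6\eta(v_2-v_1)$, so their difference tends to zero in $L^1$ as $\eta\to0$. The increment of $\log b_t^\mu$ is therefore a limit in probability of $\mathcal G$-measurable variables.

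**Convergent sum.** Put $c_k=-\mathfrak m_k(\mu)$. Lemma 4.2 with $\eta=1/4$, together with (5.3), gives
$$C_0:=\sup_k\mathbb E\int|x-c_k|\,Q_0^\mu(dx)<\infty .$$
Fix $y>2C_0$. Let $V=\log b_t^\mu(y)$ and $N_k=B(c_k,c_k+y)-\mu y$. Then $N_k$ is centred, has variance $y$, and is independent of $\mathcal G_k$.

Let $g(x)=\min\{(x-c_k)_+,y\}$. Gaussian integration by parts in (5.2) gives
$$\mathbb E[VN_k]=\mathbb E\Big[\int g\,dQ_y^\mu-\int g\,dQ_0^\mu\Big]\ge y-2C_0 .$$
By Cauchy–Schwarz, $\|V-\mathbb E[V\mid\mathcal G_k]\|_2\ge(y-2C_0)/\sqrt y$ for every $k$. By martingale convergence, $V\ne\mathbb E[V\mid\mathcal G]$, so $b_t^\mu$ is not $\mathcal G$-measurable. ∎

### 5.3 From the layers to the sheet – proof of Proposition 2.6

Let $\mathcal G=\sigma(\mathcal Z_n(t,\cdot):n\ge1)$, and let $M_n$ refer to the times $0$ and $t$. By reflection and continuity it suffices to treat $x>0$.

**Step 1: $M_n(\vec0,\cdot)$ is $\mathcal G$-measurable.** Apply Lemma 3.1(iii) to $Z(0,x_1;t,\cdot),\dots,Z(0,x_n;t,\cdot)$, with $x_1<\dots<x_n$. Here
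$$\kappa_mW_m(a)=\Delta(x_1,\dots,x_m)\,M_m\big((x_1,\dots,x_m),a\vec1\big).$$
Multiplying each $W_m$ by a constant $d_m$ multiplies the generated $n\times n$ determinant by $d_n$. So we may drop the Vandermonde factors: $\Delta(\vec y)M_n(\vec x,\vec y)$ is a fixed continuous functional of the functions $a\mapsto M_m((x_1,\dots,x_m),a\vec1)$, $m\le n$. Let $\vec x\to\vec0$ and use Proposition 2.1(ii).

**Step 2: Wronskians of backward Busemann functions.** Put $q=k/x$. Choose slopes $\lambda_1<\dots<\lambda_k$ in $[-q-\frac12,\,-q-\frac12+\frac1k]$, and let $\lambda_{k+1}=0$. We take $k$ large, so that $\lambda_k<0$.

Apply Proposition 2.3 to the time-reversed noise. It gives $\mathcal F_{[t,\infty)}$-measurable Busemann functions $g_j$ at time $t$, with slopes $\lambda_j$ and $g_j(0)=1$. Their backward evolutions have the form
$$\phi_j(x'):=\int Z(0,x';t,y)\,g_j(y)\,dy=c_j\,u_j(x').$$
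Here $c_j>0$, and $u_j$ is given by (2.1) for independent Brownian motions with drifts $\lambda_j$. The functions $g:=g_{k+1}$ and $\phi:=\phi_{k+1}$ do not depend on $k$.

The weights generating the $u_j$ equal one at $0$. So Lemma 3.1(i) gives, for $n\le k+1$,
$$D_n:=\lim_{\vec x\to\vec0}\frac{\det[\phi_i(x_j)]_{i,j\le n}}{\Delta(\vec x)}=\kappa_nc_1\cdots c_n .$$
On the other hand, by Cauchy–Binet,
$$\frac{\det[\phi_i(x_j)]}{\Delta(\vec x)}=\int_{\mathbb W_n}M_n(\vec x,\vec y)\,\Delta(\vec y)\det[g_i(y_j)]\,d\vec y . \tag{5.4}$$
The integrand is non-negative and converges pointwise as $\vec x\to\vec0$.

Condition on $\mathcal F_{[t,\infty)}$. By Proposition 2.1(ii), the mean of the integrand has Gaussian decay in $\vec y$, uniformly for $\vec x$ near $\vec0$, because the $g_i$ grow at most exponentially. Hence the mean of (5.4) converges to the mean of the same integral at $\vec x=\vec0$. By Scheffé's lemma, $D_n$ equals the right side of (5.4) at $\vec x=\vec0$.

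Step 1 now shows that $c_{k+1}=k!\,D_{k+1}/D_k$ is measurable with respect to $\mathcal G\vee\mathcal F_{[t,\infty)}$.

**Step 3: moving the starting point.** Let $\gamma_k$ be the Gamma distribution with shape $k$ and rate $q$. It has mean $x$ and variance $x^2/k$. By (2.1) and (4.1),
$$q^ku_{k+1}(x)=\int_0^\infty e^{B_{k+1}(x-T)}\,e^{\delta'T}R^{(T)}\,\gamma_k(dT).$$
Here $0\le\delta'\le1/k$, and $R^{(T)}$ has the law of $R_k(T)$ and is independent of $B_{k+1}$.

The measure $\gamma_k$ concentrates at $T=x$, where $B_{k+1}(x-T)$ vanishes. The region $T>2x$ contributes at most $\int_{2x}^\infty e^{2T}\gamma_k(dT)\to0$ in mean. On $T\le2x$, Lemma 4.1(ii) applies. It follows that $q^ku_{k+1}(x)\to1$ in $L^1$. Therefore, in probability,
$$\phi(x)=\lim_{k\to\infty}k!\,\Big(\frac xk\Big)^k\,\frac{D_{k+1}}{D_k},$$
and $\phi(x)$ is $\mathcal G\vee\mathcal F_{[t,\infty)}$-measurable.

**Step 4: removing the auxiliary randomness.** Put
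$$H(y)=Z(0,x;t,y)-\mathbb E[Z(0,x;t,y)\mid\mathcal G].$$
By Step 3 and the independence of $\mathcal F_{[0,t]}$ and $\mathcal F_{[t,\infty)}$, we have $\int H(y)g(y)\,dy=0$ almost surely.

The process $\log g$ is a driftless Brownian motion independent of $\mathcal F_{[0,t]}$. Let $\chi$ be smooth and compactly supported, with $\chi(0)=0$. Multiply the last identity by the Cameron–Martin density for the shift by $\chi$, and condition on $\mathcal F_{[0,t]}$. This gives
$$\int H(y)\,e^{|y|/2}e^{\chi(y)}\,dy=0\quad\text{almost surely}.$$
Letting $\chi$ run through a countable dense family shows that $H=0$ almost everywhere. So $Z(0,x;t,y)$ is $\mathcal G$-measurable for almost every $y$, and by continuity for every $y$. ∎

## References

[AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

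[ARS] T. Alberts, F. Rassoul-Agha, M. Simper. Busemann functions and semi-infinite O'Connell–Yor polymers. *Bernoulli* 26 (2020).

[CH] I. Corwin, A. Hammond. KPZ line ensemble. *Probab. Theory Related Fields* 166 (2016).

[CN] I. Corwin, M. Nica. Intermediate disorder directed polymers and the multi-layer extension of the stochastic heat equation. *Electron. J. Probab.* 22 (2017).

[COSZ] I. Corwin, N. O'Connell, T. Seppäläinen, N. Zygouras. Tropical combinatorics and Whittaker functions. *Duke Math. J.* 163 (2014).

[CS] F. Colomo, A. Sportiello. Arctic curves of the six-vertex model on generic domains: the tangent method. *J. Stat. Phys.* 164 (2016).

[CSZ] F. Caravenna, R. Sun, N. Zygouras. Polynomial chaos and scaling limits of disordered systems. *J. Eur. Math. Soc.* 19 (2017).

[DS] D. Dauvergne, F. Syed. Bulk heights of the KPZ line ensemble. arXiv:2602.06876.

[DV] D. Dauvergne, B. Virág. The directed landscape from Brownian motion. arXiv:2405.00194.

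[EJS] E. Emrah, C. Janjigian, T. Seppäläinen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. *Probab. Math. Phys.* 4 (2023).

[GRSS] S. Groathouse, F. Rassoul-Agha, T. Seppäläinen, E. Sorensen. Jointly invariant measures for the Kardar–Parisi–Zhang equation. *Ann. Probab.* 53 (2025).

[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. Ergodicity and synchronization of the Kardar–Parisi–Zhang equation. arXiv:2211.06779.

[K] S. Karlin. *Total Positivity*, Vol. I. Stanford University Press, 1968.

[LS] B. Landon, P. Sosoe. Upper tail bounds for stationary KPZ models. *Comm. Math. Phys.* 401 (2023).

[LW] C. H. Lun, J. Warren. Continuity and strict positivity of the multi-layer extension of the stochastic heat equation. *Electron. J. Probab.* 25 (2020).

[N] M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. *Electron. J. Probab.* 26 (2021).

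[OW] N. O'Connell, J. Warren. A multi-layer extension of the stochastic heat equation. *Comm. Math. Phys.* 341 (2016).

[OY] N. O'Connell, M. Yor. Brownian analogues of Burke's theorem. *Stochastic Process. Appl.* 96 (2001).

[VW] B. Virág, X. Wu. Actions in the Airy line ensemble and convergence to the Airy sheet. arXiv:2511.11207.

[W] X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
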